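# Closed-string SYZ mirror symmetry with singular fibres in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed symplectic Calabi–Yau manifold with a Lagrangian torus fibration whose singular fibres are skeleta of Gross–Siebert local models. If the regular fibres are unobstructed, we construct a smooth proper analytic space $Y$ over the Novikov field and identify relative symplectic cohomology, as a sheaf on the base, with polyvector fields on $Y$. If the fibre class is nonzero, then $Y$ is Calabi–Yau and $QH^*(M)\cong H^*(Y,\wedge^*T_Y)$ as rings. We prove unobstructedness whenever the base is polyhedral and has no parallel bivector field.

## 1. Introduction

Let $\Lambda$ be the Novikov field over $\mathbb C$, with variable $T$ and valuation ring $\Lambda_0$. Let $M$ be a closed connected symplectic $2n$-manifold, graded by a trivialization of its canonical bundle. For compact $K\subset M$, let $C(K)$ be the relative symplectic cochain complex over $\Lambda_0$, and put $SH^*(K)=H^*(C(K))\otimes\Lambda$.

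An *SYZ fibration* is a continuous surjection $\pi:M\to B$ to a compact metrizable space which, over a dense connected open set $B_0$, is a smooth bundle of Lagrangian tori of Maslov class zero. We write $F_b=\pi^{-1}(b)$, and $F$ for a regular fibre.

The closed-string mirror programme [GV2, V2] predicts that $P\mapsto SH^*(\pi^{-1}P)$ is the sheaf of polyvector fields of a non-archimedean mirror. Quantum cohomology should then be recovered by descent.

### Previous results

- Groman [G1, Theorem 5] computes this sheaf over $B_0$ in all dimensions, additively and modulo a small power of $T$.
- Groman and Varolgunes [GV2] construct the mirror from $SH^0$ for certain noncompact nodal four-manifolds. In that setting they conjecture the global ring isomorphism with polyvector fields. They also ask whether the gluing properties can be proved without explicit computation.
- Groman [G2] expresses ambient symplectic cohomology as a deformation of the intrinsic one, assuming finite boundary depth. He shows that the order of the first obstruction is concave under flux, so its vanishing propagates through $B_0$.
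- The strongest result is [G3], for $n=2$. There the regular fibres are shown to be unobstructed by an index argument special to that dimension. The mirror is extended across a broad class of singular fibres as a normal Gorenstein surface.

Family Floer theory constructs a mirror over $B_0$ under unobstructedness hypotheses [Yu], and [STV] gives an open-string criterion for unobstructedness. Mirror theorems for many algebraic families are known by methods that start from an explicit mirror or a degeneration, for example [Gi, BH]. To my knowledge, no Floer-theoretic construction from a fibration has produced a compact mirror across singular fibres for $n\ge3$.

### New results

Call $F_b$ *unobstructed* if the torsion of $H^*(C(F_b))$ is killed by every positive power of $T$. For regular fibres this is the vanishing of the deformation differential of [G2].

Call $\pi$ *polyhedral* if $B$ is covered by the images of finitely many continuous maps $\sigma\to B$ from compact convex $n$-polytopes, each sending the vertices into $B_0$ and the interior into $B_0$ by an affine local diffeomorphism. Gross–Siebert bases have this property. They keep it when the discriminant is thickened inside the codimension one cells, away from the vertices of the polytopes.

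**Theorem A.** *Let $\pi$ be an SYZ fibration with arbitrary singular fibres.*

1. *Suppose $\pi$ is polyhedral and $H^2(F;\mathbb Q)$ has no nonzero monodromy-invariant class. Then all regular fibres are unobstructed.*
2. *Suppose the regular fibres are unobstructed. For all rational convex polytopes $Q$ near a given point of $B_0$, there are isomorphisms of Gerstenhaber algebras*
$$SH^*(\pi^{-1}Q)\cong\Gamma(\mathrm{val}^{-1}Q,\wedge^*T_{\mathbb G_m^n}),$$
*compatible with restriction. Here $\mathrm{val}:(\mathbb G_m^n)^{\rm an}\to\mathbb R^n$ is the valuation map.*

The monodromy hypothesis is the tropical form of the condition $h^{2,0}=0$.

Section 2 defines *tame* fibrations. Their singular fibres are products of tori with skeleta of *tame models*.

**Theorem B.** *Let $\pi$ be a tame SYZ fibration whose regular fibres are unobstructed.*

1. *There is a connected smooth proper Berkovich space $Y$ of dimension $n$ over $\Lambda$, with a continuous surjection $\check\pi:Y\to B$ modelled on $\mathrm{val}$ over $B_0$.*
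2. *The sheaf associated with $U\mapsto SH^*(\pi^{-1}\overline U)$ is isomorphic to $\check\pi_*\wedge^*T_Y$ as a sheaf of Gerstenhaber algebras.*
3. *Suppose $[F]\ne0$ in $H_n(M;\mathbb Q)$. Then $Y$ has a nowhere vanishing $n$-form whose divergence is the Floer BV operator, and there is an isomorphism of graded rings*
$$QH^*(M;\Lambda)\cong\bigoplus_{i+q=*}H^i(Y,\wedge^qT_Y).$$

Unobstructedness is supplied by Theorem A, or by [G3] when $n=2$. Part 3 is the closed, higher-dimensional form of the conjecture of [GV2].

**Theorem C.** *The Gross–Siebert local models*
$$X_{k,l}=\{x_0\cdots x_k=1+y_1+\dots+y_l\}\subset\mathbb C^{k+1}\times(\mathbb C^*)^l,\qquad k,l\ge1,$$
*and all their products are tame models.*

These include the focus-focus singularity $X_{1,1}$ and the positive and negative vertices in dimension three.

**Corollary D.** *Let $n=3$, $b_1(M)=0$ and $[F]\neq0$. Let $\pi$ be tame and satisfy the hypotheses of Theorem A(1). Then $H^2(M;\Lambda)\cong H^1(Y,T_Y)$, and the Gromov–Witten cubic form is the Yukawa coupling of $Y$ up to a nonzero scalar. All these hypotheses hold for the standard SYZ model of Schoen's threefold.*

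The fibration is an input. In particular, I do not construct tame fibrations with vertices on closed manifolds, although the local models of [EM] suggest that they exist. I also do not prove that $Y$ is algebraic.

**Method.** The transfer of the Floer complex to a local model in Section 3 is a version of [G2, Theorem B], proved here with the barriers of [H, G1]. The use of concavity comes from [STV, G2]. The new ingredient is the systematic use of the Gerstenhaber bracket. It carries unobstructedness into the singular fibres, forces the local mirrors to be smooth, and makes restriction maps étale. A Koszul argument then glues the charts without computing any wall-crossing map.

## 2. Inputs and definitions

We write $v=-\log\|\cdot\|$ for elements of Banach spaces over $\Lambda$ and for multilinear maps, with $v(T^a)=a$. The notation $O(T^a)$ means $v\ge a$.

We use the following known results.

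**(F1)** [AGV, TV]. The complex $C(K)$ is complete and torsion-free. It is an algebra over chains on the operad of framed genus zero curves, strictly functorially under restriction.

It is homotopy equivalent, compatibly with restriction, to the completed Floer telescope of any acceleration datum. Such a datum is an increasing sequence of Hamiltonians tending to $0$ on $K$ and to $+\infty$ elsewhere. Solutions are weighted by their topological energy.

The usual counts make $SH^*(K)$ and $H_\lambda(K)=H^*(C(K)/T^\lambda)$ into BV algebras. We have $SH^*(M)=QH^*(M;\Lambda)$, with zero BV operator. Its unit $e$ restricts to the unit of each $SH^*(K)$. For $\delta>0$, the class $T^\delta e$ is represented in $C(M)$ and acts on $H_\lambda(K)$ as $T^\delta$.

**(F2)** [V1, Theorem 1.3.4; V2]. Suppose the components of a map $M\to\mathbb R^N$ are smooth and Poisson commute. Then $C$ satisfies Mayer–Vietoris for preimages of compact sets.

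**(F3)** [GV1, Propositions 2.8–2.9; AGV, appendix on open manifolds]. For a Liouville manifold $X$, the analogous complex $C_X(K)$ has truncated cohomology and operations independent of the acceleration datum. One may use growing slopes at infinity, a fixed small slope, or split Hamiltonians on a product. The last choice gives the Künneth formula.

**(F4)** [Ab; GV2, §5; G2]. We have $SH^*(T^*\mathbb T^r)=\mathbb C[z^{\pm1}]\otimes\wedge[\theta_1,\dots,\theta_r]$. This is the algebra of polyvector fields on $(\mathbb C^*)^r$, with $\theta_j=z_j\partial_{z_j}$. For a convex polytope $Q$, the uncompleted telescope for $\mathbb T^r\times Q$ has torsion-free cohomology, spanned by the $T^sz^m\theta_I$ with $s+\min_Q\langle m,\cdot\rangle>0$.

### Tameness

A *gauge* on a finite type Liouville manifold is a proper continuous function $\mu\ge0$, homogeneous of degree one for the Liouville flow, that vanishes exactly on the skeleton. For $a>0$, let $SH^{<a}$ be the limit of Floer cohomology over Hamiltonians that at infinity are positive, homogeneous and less than $a\mu$. For a symplectic cohomology class $y$, let $\alpha(y)$ be the infimum of those $a$ for which $y$ comes from $SH^{<a}$.

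**Definition 2.1.** A graded Liouville manifold $X'$ is a *tame model* if $A'=SH^*(X';\mathbb C)$ satisfies the following for some gauge.

- **(T1)** $A'$ is the Gerstenhaber algebra of polyvector fields on a smooth irreducible affine variety of dimension $\frac12\dim_{\mathbb R}X'$.
- **(T2)** There is $c$ such that every class in $SH^{<a}$ that vanishes in $A'$ already vanishes in $SH^{<a+c}$.
- **(T3)** $A'^0$ has finitely many generators $x_i$, with positive weights $a_i\ge\alpha(x_i)$, such that every $f\in A'^0$ is a polynomial in them of weighted degree at most $\alpha(f)$.

These conditions depend only on the graded Liouville isomorphism class. A point is a tame model.

**Definition 2.2.** An SYZ fibration is *tame* if both of the following hold.

1. For some embedding $B\subset\mathbb R^N$, the components of $\pi$ are smooth and Poisson commute.
2. $B$ is a finite disjoint union of subsets, called strata, one of which is $B_0$, and every $b$ has a *chart*. A chart is a graded symplectic embedding of a neighbourhood of $F_b$ into $X=X'\times T^*\mathbb T^r$, with $X'$ tame and $\dim X=2n$. It must take $F_b$ onto $\mathrm{Skel}(X')\times\mathbb T^r\times\{0\}$, and each nearby fibre over the same stratum onto a set $\mathrm{Skel}(X')\times\mathbb T^r\times\{u\}$.

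At a regular point of any SYZ fibration, action-angle coordinates give a chart in which $X'$ is a point.

### The model complexes

Fix a chart. Then $A=SH^*(X)$ is the algebra of polyvector fields on a smooth irreducible affine $n$-fold $V$. For $t\ge0$ and a rational convex polytope $Q$, possibly a point, put
$$K(t,Q)=\{\mu\le t\}\times\mathbb T^r\times Q,\qquad K_t=K(t,[-t,t]^r).$$
Thus $K_0=F_b$, and the $K_t$ with $t>0$ form a neighbourhood basis of $F_b$.

For $K=K(t,Q)$, let $A_K$ be the completion of $A\otimes\Lambda$ for the valuation
$$v_K\Big(\sum T^\lambda y_{\lambda,m,I}\,z^m\theta_I\Big)=\min\Big(\lambda-t\alpha(y_{\lambda,m,I})+\min_Q\langle m,\cdot\rangle\Big).$$
Here the sum runs over distinct triples $(\lambda,m,I)$, and $0\ne y_{\lambda,m,I}\in A'$.

**Lemma 2.3.** *For every $\epsilon>ct$, the completed telescope $C_X(K)\otimes\Lambda$ has a deformation retraction $(\mathsf i,\mathsf p,\mathsf h)$ onto its cohomology $A_K$, with all three maps $O(T^{-\epsilon})$. The product and bracket on $A_K$ have $v\ge0$.*

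*Proof.* On $X'$, use convex radial Hamiltonians for smooth Liouville domains decreasing to $\{\mu\le t\}$. By exactness, the uncompleted telescope is the Rees complex of the action filtration. Its cohomology is $\bigoplus_{s>0}SH^{<s/t}\,T^s$, with scalars extended to $\Lambda_0$. For $t=0$, read $SH^{<\infty}=A'$.

By (T2), the torsion is killed by $T^{ct}$. This remains true after tensoring with the torsion-free module in (F4). Since the torsion is bounded, completion commutes with cohomology. So the torsion of $H^*(C_X(K))$ is killed by $T^{ct}$, and the quotient by torsion is the open unit ball of $A_K$. The product and bracket preserve this ball.

Consequently, for any acceleration datum, every boundary $y$ has a primitive of valuation at least $v(y)-ct$. In particular, the boundaries form a closed subspace. In a Banach space of countable type, every closed subspace admits projections of norm arbitrarily close to one [BGR, §2.7.1]. Apply this to the cocycles and the boundaries. ∎

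## 3. Transfer to the model

Call $K(t,Q)$ *standard* if $t\le t_0$ and $Q\subset[-t_0,t_0]^r$. The number $\hbar>0$ below depends only on the chart, and $t_0$ is chosen afterwards.

The letter $L$ denotes a constant depending only on the model; it is increased finitely many times. An element or multilinear map is *small* if it is $O(T^{\hbar-Lt_0})$. We write $x\approx y$ if $x-y$ is small. We take $Lt_0<\hbar/20$ and put $\eta=\hbar/2$.

**Proposition 3.1.** *There is $\hbar>0$ with the following property. Let $K=K(t,Q)$ be standard, and let $ct<\epsilon\le(c+1)t_0$. There are a small differential $d_K$ on $A_K$ and inverse homotopy equivalences*
$$\mathsf i_K:(A_K,d_K)\rightleftarrows C(K)\otimes\Lambda:\mathsf p_K,$$
*with maps and homotopies $O(T^{-\epsilon})$. The transferred product, bracket, unit and restriction maps differ from those of the model by small terms.*

*Proof. Step 1: Floer data.* Choose a Liouville domain $\{R\le1\}$ inside the chart, with radial coordinate $R$. Take $t_0$ so that standard sets lie in $\{R<\frac12\}$. Fix a contact type almost complex structure on $\mathcal N=\{\frac12\le R\le1\}$.

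Fix a $C^2$-small Morse function $g\ge0$ on $M\setminus\{R<\frac12\}$, equal to $\kappa R$ on $\mathcal N$. Here $2\kappa>0$ is less than every Reeb period. On $X$, put $g=\kappa R$ on all of $\{R\ge\frac12\}$.

Use acceleration data that equal $g+c_j$ outside $\{R<\frac12\}$, with $c_{j+1}\ge c_j+1$. For the output of the product, use a second sequence of the form $2g+c'_j$ there.

Monotone data for continuation maps, the BV operator and the product can be chosen so that on $\mathcal N$ the equation is
$$(du-X_g\otimes\gamma)^{0,1}=0.$$
The domain $(\Sigma,\gamma)$ belongs to a fixed finite list:

- the cylinder with $\gamma=dt$ or $2\,dt$;
- the cylinder with $\gamma=k(s)\,dt$, for one fixed $k$ increasing from $1$ to $2$;
- the pair of pants with a closed $\gamma$ of weights $1,1,2$.

No solution lies entirely in $\mathcal N$, so perturbations for transversality can be made elsewhere. We use the same data on $\{R\le1\}$ for $M$ and for $X$.

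*Step 2: a barrier.* We claim that, for some $\hbar\in(0,1)$, no solution of energy less than $\hbar$ meets $\{R=\frac34\}$.

We first use the packing argument of [G1]. Let $u$ have geometric energy $E$, and suppose $|R(u(z))-\frac34|\le\frac1{16}$. Suppose that a point within distance $\delta$ of $z$ is mapped outside $\{|R-\frac34|\le\frac18\}$.

The graph of $u$ is pseudoholomorphic in $\Sigma\times\mathcal N$, which has bounded geometry. Along the connecting segment we find at least $c_1/\delta$ disjoint balls of radius $\delta$ centred on the graph. By monotonicity, each contains graph area at least $c_2\delta^2$. They lie over a disc of radius $2\delta$, so
$$c_1c_2\delta\le c_3(E+\delta^2).$$
This is false if $\delta$ is a small fixed number and $E\le\delta^2$.

Now suppose that solutions with energy tending to zero meet $\{R=\frac34\}$. They map discs of radius $\delta$ about the intersection points into $\mathcal N$. By elliptic estimates, a subsequence converges on smaller discs to a solution of $du=X_g\otimes\gamma$. The limit stays in $\{R=\frac34\}$.

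Every point of $\Sigma$ lies on a loop of bounded length with $\int\gamma\in[1,2]$. Repeating the argument along such a loop gives a closed Reeb orbit of period at most $2\kappa$. This contradiction proves the claim.

*Step 3: perturbation.* Modulo $T^\hbar$, the complexes and operations split into inner and outer parts. The inner parts agree for $M$ and $X$, and $X$ has no outer generators. Outer trajectories from stage $j$ to stage $j+1$ have topological energy at least $1$. Hence, for $\lambda\le\hbar$, the BV algebras $H_\lambda(K)$ for $M$ and $X$ agree, naturally in $K$.

At chain level, the telescope differential for $M$ is an $O(T^\hbar)$ perturbation of a direct sum. One summand is the telescope for $X$, and the other is the cone of the identity on the outer generators. This sum retracts onto $A_K$ by Lemma 2.3.

The series in the homological perturbation lemma converge because $\hbar>\epsilon$. They give $d_K$, $\mathsf i_K$ and $\mathsf p_K$, where $d_K$, $\mathsf i_K-\mathsf i$ and $\mathsf p_K-\mathsf p$ are $O(T^\lambda)$ with $\lambda=\hbar-2\epsilon$.

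Let $v(x),v(y)\ge0$. Modulo $T^\lambda$, the elements $T^\epsilon\mathsf i_Kx$ and $T^\epsilon\mathsf i_Ky$ are cocycles, and $T^\epsilon\mathsf p_K$ kills boundaries. So $T^{3\epsilon}\mathsf p_K(\mathsf i_Kx\cdot\mathsf i_Ky)$ is determined modulo $T^\lambda$ by the product on $H_\lambda(K)$. It therefore agrees modulo $T^\lambda$ with the same expression in $X$, which is $T^{3\epsilon}xy$.

The bracket and restriction maps are treated in the same way. Finally, $T^\epsilon e$ and $T^\epsilon1$ both act on $H_\lambda(K)$ as $T^\epsilon$. Hence $T^{2\epsilon}e=T^{2\epsilon}1$ there, and $\mathsf p_Ke\approx1$. ∎

We record two consequences.

**Vanishing is intrinsic.** If $d_K=0$, the homotopy shows that the torsion of $H^*(C(K))$ is killed by $T^\epsilon$. If $d_K\ne0$, take a boundary $y\in A_K$ with $v(y)=0$. Since $d_K$ is small, $T^\epsilon\mathsf i_Ky$ is a torsion class that is not killed by $T^\eta$. When $t=0$, we can take $\epsilon$ arbitrarily small. Hence $F_b$ is unobstructed if and only if $d_{K_0}=0$.

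**Comparison maps.** Let $K'\subset K$ be standard sets, possibly in different charts, with parameters $\epsilon',\epsilon$. The chain map
$$\psi=\mathsf p_{K'}\circ\mathrm{res}\circ\mathsf i_K\tag{3.1}$$
is $O(T^{-\epsilon-\epsilon'})$. It respects product, bracket, unit and further restriction up to chain homotopy. The errors have the form $dh\pm hd$, so their valuation is at least
$$\min(v(d_K),v(d_{K'}))-L(\epsilon+\epsilon').$$

## 4. Unobstructedness

### Generators control the differential

List the generators from (T3), together with the $z_j^{\pm1}$ of weight one, as $x_1,\dots,x_\ell$. Put $x_0=1$.

A *box* is a standard set $K=K(t,u+[-t,t]^r)$. For a box, (T3) gives rescalings $\hat x_i=T^{b_i}x_i$, with $|b_i|\le Lt_0$ and $v_K(\hat x_i)\ge0$, having the following property.

**(G)** Every $f\in A_K^0$ is a convergent sum $\sum c_I\hat x^I$ with $v(c_I)\ge v_K(f)$.

For $K_t$ we have $b_i=ta_i$. Property (G) persists if the $\hat x_i$ and the unit are changed by small terms and the monomials are formed with the transferred product. Indeed, by the ultrametric inequality each monomial changes by a small term, uniformly in $I$, and one can iterate on the remainder.

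Let $\iota_i=-[x_i,\cdot]$, which on $A$ is contraction with $dx_i$. The $dx_i$ generate the projective module $\Omega^1_V$. So there are $\xi_i\in A^1$ with
$$\sum_i\xi_i\,\iota_iy=qy\qquad(y\in A^q).\tag{4.1}$$

Put $w_K=(d_Kx_i)_{0\le i\le\ell}$ and $\tau(K)=\min_iv_K(d_Kx_i)$.

**Lemma 4.1.** *For a box $K$, we have $\tau(K)-Lt_0\le v(d_K)\le\tau(K)+Lt_0$. For boxes $K'\subset K$,*
$$v_{K'}(w_{K'}-w_K)\ge\tau(K)+\eta.\tag{4.2}$$
*In particular, $\tau(K')\ge\tau(K)$.*

*Proof.* The upper bound is immediate. The transferred product is a chain map, so (G) and the Leibniz rule give the lower bound in degree zero.

By (4.1), an element $y$ of positive degree satisfies $v(y)\ge\min_iv([x_i,y])-Lt_0$. The same holds for the transferred bracket, because the difference is small. Apply this to $d_Ky$, using
$$[x_i,d_Ky]=\pm d_K[x_i,y]\pm[d_Kx_i,y].$$
Induction on the degree gives the lower bound.

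The transferred restriction $\rho$ is a chain map that differs from the natural map $A_K\to A_{K'}$ by a small term. The identity $\rho\,d_Kx_i=d_{K'}\rho x_i$ therefore gives
$$v_{K'}(w_{K'}-w_K)\ge\min(\tau(K),\tau(K'))+\eta.$$
Since $v_{K'}(w_K)\ge\tau(K)$, this forces $\tau(K')\ge\tau(K)$, and (4.2) follows. ∎

**Lemma 4.2.** *Either $d_{K_t}=0$ for all $t\in[0,t_0]$, or $\tau(K_0)$ is finite and $\tau(K_t)\to\tau(K_0)$ as $t\to0$.*

*Proof.* The function $f(t)=\tau(K_t)$ is nonincreasing, so we may assume $f(t_0)<\infty$. Whenever $f(t)<\infty$, (4.2) gives
$$\min(f(s),f(t)+\eta)=\min(v_{K_s}(w_{K_t}),f(t)+\eta)\qquad(0\le s\le t).$$
The right side is a minimum of finitely many affine functions of $s$.

Let $t^*$ be the infimum of those $t$ such that $f$ is finite, continuous and concave on $[t,t_0]$. The formula shows that $t^*<t_0$. By concavity, $f$ has a finite supremum on $(t^*,t_0]$. Choose $t>t^*$ with $f(t)$ within $\eta/2$ of this supremum.

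The formula then shows that $f$ is finite, continuous and concave on a neighbourhood of $[t^*,t]$ in $[0,t]$. Hence $t^*=0$, and $f$ is finite and continuous at $0$. ∎

### Regular fibres

*Proof of Theorem A(1).* Work in a regular chart, and write $F_u$ for the fibre at $u$. By Lemmas 4.1 and 4.2, the set of unobstructed fibres is open.

*The leading obstruction.* Suppose $d=d_{F_u}\ne0$. Using the model bracket, define
$$\Pi_u(f,g)=[df,g]\quad(f,g\in A_{F_u}^0),\qquad\Psi(u)=v(\Pi_u).$$
A vector field satisfies $v(\xi)=\min_kv(\xi(z_k)/z_k)$. So $\Psi(u)$ is the valuation of $d$ in degree zero. By Lemma 4.1 it is finite and within $Lt_0$ of $\tau(F_u)$.

The transferred product and bracket are chain maps, and $[f,g]=0$ for degree reasons. Hence $\Pi_u$ is a skew biderivation up to $O(T^{\Psi(u)+\eta})$. After rescaling the $z_j$ to have valuation zero, its leading term is a nonzero bivector field $\overline\Pi_u$ on $(\mathbb C^*)^n$.

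*A local formula.* Suppose the central fibre is obstructed. By Lemma 4.2, choose $t>0$ with $\tau(K_t)>\tau(K_0)-\eta/2$. Consider the convergent Laurent series
$$P^{jk}=[d_{K_t}z_j,z_k]/(z_jz_k).$$
By (4.2), it differs from $\Pi_u(z_j,z_k)/(z_jz_k)$ by terms of valuation greater than $\Psi(0)+\eta/4$. Thus, for $u$ near $0$,
$$\Psi(u)=\min_{j,k}v_{F_u}(P^{jk}),\tag{4.3}$$
and $\overline\Pi_u$ is the leading part of $P$ at $u$.

So the obstructed set is also open, and $\Psi$ is continuous and locally concave on it. Since $B_0$ is connected, we may assume for a contradiction that all regular fibres are obstructed.

*Independence of choices.* Compare two choices of transfer near $b\in B_0$, using the same action coordinates centred at $b$. We first compare choices within one chart. This allows us to take $\epsilon$ as small as we wish when comparing two charts.

The maps (3.1) in the two directions are mutually inverse and multiplicative up to errors of positive valuation. On $A^0_{F_u}$ the valuation is multiplicative. Applying $\psi$ to squares therefore shows that $v(\psi)\ge0$ in degree zero.

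Thus $\psi$ is an isometry in degree zero, and it intertwines the two forms $\Pi_u$ to leading order. In particular, $\Psi$ is well defined on $B_0$.

The reduction of $\psi$ at $b$ is an automorphism of $\mathbb C[z^{\pm1}]$. It has the form $z^m\mapsto c_mz^{\beta m}$ with $\beta\in GL_n(\mathbb Z)$. Now apply $\psi$ to $z^m$ over a small cube and restrict to $F_u$, with $u$ near $0$. The result has valuation $\langle m,u\rangle$ by the isometry at $u$, and valuation $\langle\beta m,u\rangle$ by its leading term. So $\beta=1$, and translation-invariant bivector fields are identified independently of choices.

*The minimum principle.* An interior point of a polytope is a convex combination of interior points arbitrarily close to the vertices. So on the interior of each polytope in the polyhedral cover, $\Psi$ is at least its minimum over the vertices. The interiors have dense image, so $\Psi$ attains its minimum on $B_0$. Being locally concave, it is constant.

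By (4.3), every leading monomial of $P$ then has exponent zero. Hence $\overline\Pi$ is a nonzero locally constant section of $\wedge^2H^1(F_b;\mathbb C)=H^2(F_b;\mathbb C)$. This contradicts the hypothesis. ∎

### Singular fibres

**Proposition 4.3.** *Suppose the regular fibres are unobstructed. Then, in any chart, $d_{K_t}=0$ for all $t\le t_0$.*

*Proof.* Suppose not, and put $\tau_0=\tau(K_0)<\infty$. Choose $t_1>0$ with $\tau(K_{t_1})>\tau_0-\eta/2$.

Some component of $T^{-\tau_0}w_{K_{t_1}}$ has the form $y+w'$, where $0\ne y\in A^1$ and $v_{K_0}(w')>0$. By (4.2), there is therefore $\delta>0$ such that, for all sufficiently small $t>0$, the element $y$ differs from a $d_{K_t}$-boundary by $O(T^\delta)$.

The Gerstenhaber ideal generated by $y$ is all of $A$. Indeed, it contains a nonzero function $\iota_iy$. In characteristic zero, a nonzero ideal of $\mathcal O(V)$ stable under all derivations is the unit ideal. So $1$ is obtained from $y$ by a fixed finite sequence of sums, and of products and brackets with elements of $A$.

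Choose a regular fibre $F'\subset K_t$, and form the comparison map $\psi:A_{K_t}\to A_{F'}$ with $\epsilon,\epsilon'\le(c+1)t$. The target has zero differential, so $\psi$ kills boundaries. Hence $v(\psi y)\ge\delta-Lt$.

Applying the fixed sequence of operations gives
$$v(\psi1)\ge\min(\delta,\eta)-L't,$$
with $L'$ independent of $t$. This is positive for small $t$. But $\psi1$ differs from the unit of $SH^*(F')$ by a term of positive valuation, and that unit has valuation zero. This is a contradiction. ∎

## 5. The local mirrors

From now on the regular fibres are unobstructed. Thus $SH^*(K_t)$ is the Banach space $A_{K_t}$, with a Gerstenhaber structure that differs from the model by small terms.

**Proposition 5.1.** *For $0<t\le t_0$, the algebra $SH^0(K_t)$ is strictly affinoid and smooth of pure dimension $n$. The bracket identifies $SH^*(K_t)$ with its Gerstenhaber algebra of polyvector fields.*

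*For $0<s<t$, the map $SH^0(K_t)\to SH^0(K_s)$ has dense image and takes a system of affinoid generators to elements of norm less than one.*

*Proof.* Put $S=SH^*(K_t)$. All operations below are those of $S$.

*Affinoidness.* By (G), the $\hat x_i$ define a surjection $\Phi$ from a Tate algebra onto $S^0$. Every element has a preimage of no larger norm. On $K_s$, the restrictions of the $x_i$ still generate topologically, by the perturbed form of (G). The restriction of $\hat x_i$ has valuation at least $\min((t-s)a_i,\eta)>0$.

*The exterior algebra.* Since $S^{-1}=0$, the operator $\mathcal E=\sum\xi_i\iota_i$ is $S^0$-linear. By (4.1), $\mathcal E\approx q$ on $S^q$, so it is invertible for $q\ge1$. Hence $S^1$ generates $S$ over $S^0$. Moreover,
$$y=\sum_i(\iota_iy)\,\mathcal E^{-1}\xi_i\qquad(y\in S^1).$$
So $S^1$ is finite projective, and the $\iota_i$ generate its dual.

Iterated contractions with the $\iota_i$ therefore separate the elements of $\wedge^qS^1$. They factor through $S^q$, because each $\iota_i$ is a derivation of $S$. Thus $S=\wedge^*S^1$.

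In $A$ there are $\nu_I\in A^n$ with $\sum_I\iota_{i_1}\cdots\iota_{i_n}\nu_I=1$. In $S$ the same sum is close to the unit, hence invertible. After rescaling the $\nu_I$, we have
$$\sum_I\iota_{i_1}\cdots\iota_{i_n}\nu_I=e\quad\text{in }S.\tag{5.1}$$
So $S^1$ has rank at least $n$ everywhere.

*Smoothness.* Let the polynomials $\Theta_j$ generate the ideal of $V\subset\mathbb A^\ell$. Their values in $S^0$ are small. Subtracting small power series turns them into elements of $\ker\Phi$.

The $(\ell-n)$-minors of the Jacobian of the $\Theta_j$ generate the unit ideal of $A^0$. This identity persists under small perturbation. So the module $\Omega^1$ of continuous differentials of $S^0$ is locally generated by $n$ elements.

The bracket defines a surjection $\Omega^1\to(S^1)^\vee$. By the two rank bounds, it is an isomorphism of projective modules of rank $n$. In characteristic zero this implies that $S^0$ is smooth of dimension $n$. It also gives $S^1=\mathrm{Der}(S^0)$. The Jacobi and Leibniz identities then force the bracket to be the Schouten bracket. ∎

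*Proof of Theorem A(2).* In a regular chart, write $A_Q$ and $v_Q$ for the model over $Q$. We have $v_Q(f)=\min_{u\in Q}v_{F_u}(f)$. This remains true if $f$ is restricted to $F_u$ by the transferred map. Since every $d_{F_u}$ vanishes, the differential over $Q$ vanishes.

In $SH^*(K_{t_0})$, the classes $\tilde z_j$ of $z_j$ are invertible. The matrix $[\theta_j,\tilde z_k]/\tilde z_k$ is close to the identity. Inverting it gives commuting vector fields $\tilde\theta_j\approx\theta_j$ with $[\tilde\theta_j,\tilde z_k]=\delta_{jk}\tilde z_k$.

Restrict these classes to $Q$. Checking at each $u\in Q$, where the valuation is multiplicative, gives
$$v_Q(\tilde z^m\tilde\theta_I-z^m\theta_I)\ge v_Q(z^m)+\eta.$$
So $z^m\theta_I\mapsto\tilde z^m\tilde\theta_I$ is an isometric isomorphism $A_Q\to SH^*(\pi^{-1}Q)$ of Gerstenhaber algebras. It commutes with restriction by construction. ∎

## 6. Gluing

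Assume now that $\pi$ is tame. Choose a chart at each $b$, and write $K_{b,t}$ for its sets $K_t$. Let $Y_{b,t}$ be the Berkovich spectrum of $SH^0(K_{b,t})$.

An inclusion $K_{b',s}\subset K_{b,t}$ induces a morphism $Y_{b',s}\to Y_{b,t}$. Restricting (5.1) shows that the pullbacks of the $dx_i$ span every cotangent space. So this morphism is étale in the sense of rigid geometry.

The field $\Lambda$ is algebraically closed. Hence an étale morphism of affinoids that is injective on rigid points embeds its source as an affinoid domain [BGR, §§7.3.3, 8.2.1]. By Proposition 5.1, $Y_{b,s}$ is therefore an affinoid domain in the interior of $Y_{b,t}$ for $s<t$.

Define
$$Y_b=\bigcap_{s>0}Y_{b,s},\qquad Y=\coprod_{b\in B}Y_b,$$
and let $\check\pi:Y\to B$ be the projection. Each $Y_b$ is compact and nonempty. Whenever $F_{b'}\subset\operatorname{int}K_{b,t}$, restriction gives a map $\phi_b:Y_{b'}\to Y_{b,t}$. We will show that the $\phi_b$ form an atlas.

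### Two tools

The framed little discs operad is formal in characteristic zero; see the discussion of $BV_\infty$ structures in [AGV]. So (F1) makes $K\mapsto C(K)\otimes\Lambda$ a presheaf of homotopy commutative algebras. The bar-cobar construction replaces it by a quasi-isomorphic presheaf of commutative dg algebras. Adjoin a unit and invert a cocycle representing $e$. The result is a presheaf $\mathbf C$ of unital commutative dg algebras with cohomology rings $SH^*(K)$.

**Lemma 6.1.** *Let $G$ be a contravariant functor from compact subsets of a compact $P\subset\mathbb R^N$ to graded vector spaces, with $G(\varnothing)=0$. Suppose it has Mayer–Vietoris sequences and takes decreasing intersections to direct limits. If $G$ vanishes on points, then $G(P)=0$.*

*Proof.* We show that $G(P\cap I)=0$ for every product of intervals $I$, by induction on $\dim I$. Cut $I$ in half. By induction and Mayer–Vietoris, a nonzero class stays nonzero on one half. Repeating this shrinks $I$ to a point at which the class is nonzero, which is impossible. ∎

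### Counting preimages

**Lemma 6.2.** *Let $P\subset B$ be compact, with $K_{b,s}\subset\pi^{-1}P\subset\operatorname{int}K_{b,t}$.*

1. *Every point of $Y_{b,s}$ lies in $\phi_b(\check\pi^{-1}P)$.*
2. *A rigid point of $Y_{b,s}$ has at most one preimage $y$ under $\phi_b$ with $F_{\check\pi(y)}\subset\operatorname{int}K_{b,s}$.*

*Proof.* Let $\zeta\in Y_{b,s}$ be a rigid point, with maximal ideal $\mathfrak n\subset SH^0(K_{b,t})$. Choose local coordinates $f_1,\dots,f_n\in\mathfrak n$, and represent them by cocycles in $\mathbf C(K_{b,t})$.

For compact $K\subset K_{b,t}$, let $G(K)$ be the cohomology of the Koszul complex of the $f_i$ on $\mathbf C(K)$, localized at $\mathfrak n$. For compact $P'\subset P$, put
$$G^\dagger(P')=\varinjlim G(\pi^{-1}P''),$$
where $P''$ runs over small compact neighbourhoods of $P'$ in $B$. This functor has Mayer–Vietoris sequences by (F2), and it takes decreasing intersections to direct limits.

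Étale maps are flat, so $G(K_{b',s'})=SH^*(K_{b',s'})/\mathfrak n$. Their fibres over $\zeta$ are finite and reduced. Letting $s'\to0$ gives
$$G^\dagger(\{b'\})=\bigoplus_{y\in Y_{b'},\ \phi_b(y)=\zeta}\wedge^*T_y.\tag{6.1}$$
Both $G^0(K_{b,t})$ and $G^0(K_{b,s})$ equal $\Lambda$.

*Existence.* The identity map $G^0(K_{b,t})\to G^0(K_{b,s})$ factors through $G^\dagger(P)$. By Lemma 6.1, some stalk (6.1) over $P$ is nonzero. This proves (1) for rigid points.

Suppose some other point of $Y_{b,s}$ were missed. By compactness, it would be missed by the images of finitely many $Y_{b_i,s_i}$ such that every fibre over $P$ lies in the interior of some $K_{b_i,s_i}$. The union of these images is closed and contains all rigid points of $Y_{b,s}$. Rigid points are dense, so this is a contradiction.

*The support is countable.* Let $Z\subset P$ be the set where (6.1) is nonzero. Fix $b'\in P$ and a small $K_{b',s'}\subset K_{b,t}$. Let $b''$ be a nearby point of the same stratum, with parameter $u$ in the chart at $b'$.

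For small $\delta>0$, the box $K(\delta,u+[-\delta,\delta]^r)$ is a neighbourhood of $F_{b''}$. Its differential vanishes by Lemma 4.1. On it, the restrictions of the classes $z_j^{\pm1}\in SH^0(K_{b',s'})$ have valuation at least $\pm u_j-\delta$, and their product is close to the unit. Hence $v(z_j(y))=u_j$ for every $y\in Y_{b''}$.

So $b''$ is determined by the image of $y$ in $Y_{b',s'}$. Only finitely many points of $Y_{b',s'}$ lie over $\zeta$. Thus $Z$ is locally finite in each stratum, and hence countable.

*Uniqueness.* Suppose two distinct preimages as in (2) lie over $b_1$ and $b_2$, which may coincide. Any class in $G^\dagger(\{b_1,b_2\})$ extends over the intersection of $P$ with small closed balls about these points.

Choose the radii so that the boundary spheres miss $Z$. By Lemma 6.1, $G^\dagger$ vanishes on their intersections with $P$. By Mayer–Vietoris, the class extends over $P$.

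So $G^\dagger(P)\to G^\dagger(\{b_1,b_2\})$ is onto. In degree zero its target has dimension at least two, yet the map factors through $G^0(K_{b,s})=\Lambda$. This is a contradiction. ∎

### Construction of $Y$

For each $b$, fix $s,t,P$ as in Lemma 6.2, and an open $U_b\ni b$ with $\pi^{-1}U_b\subset\operatorname{int}K_{b,s}$.

Let $b',b''\in U_b$ be distinct, and let $s'$ be small. By Lemma 6.2(1) at $b'$, every point of $Y_{b',s'}$ is $\phi_{b'}(y)$ for some $y$ lying over a small neighbourhood of $b'$. Its image in $Y_{b,t}$ is $\phi_b(y)$. The same holds at $b''$. By Lemma 6.2(2) at $b$, the étale map
$$Y_{b',s'}\sqcup Y_{b'',s'}\longrightarrow Y_{b,t}$$
is therefore injective on rigid points. So it is the embedding of an affinoid domain.

It follows that $\phi_b$ is injective on $\check\pi^{-1}U_b$. For open $U\subset U_b$, the set $\phi_b(\check\pi^{-1}U)$ is open, since it contains the neighbourhood $Y_{b',s'}$ of $Y_{b'}$ for each $b'\in U$. The transition maps are analytic, because near $Y_{b'}$ they compare two embeddings of $Y_{b',s'}$. Thus $Y$ is a smooth analytic space without boundary, and $\check\pi$ is continuous.

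The affinoids $Y_{b,s}$ and the sets $\check\pi^{-1}U$ with $U\ni b$ are cofinal neighbourhood bases of the compact set $Y_b$. So $\check\pi$ is topologically proper, and $Y$ is compact. Points in different fibres are separated by $\check\pi$, and each fibre has an affinoid neighbourhood. Hence $Y$ is separated, and therefore proper.

Over $B_0$, the $Y_{b,t}$ are polyannuli by Theorem A(2). The formula $v(z_j(y))=u_j$ shows that $\check\pi=\mathrm{val}$ there.

Restriction maps preserve brackets, so between the charts they are pullback of polyvector fields. A class in $SH^*(\pi^{-1}\overline U)$ thus defines a polyvector field on $\check\pi^{-1}U$. By Proposition 5.1 and cofinality, this is an isomorphism on stalks.

This proves Theorem B(1) and (2), apart from connectedness, which is shown next.

## 7. Quantum cohomology

Let $\mathcal C$ be the sheaf of commutative dg algebras on $B$ associated with $U\mapsto\mathbf C(\pi^{-1}\overline U)$. Put $\mathcal O=\check\pi_*\mathcal O_Y$ and $\mathcal T=\check\pi_*T_Y$. Then $\mathcal T$ is locally a summand of a finite free $\mathcal O$-module, and $\mathcal H^q(\mathcal C)=\wedge^q\mathcal T$.

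For compact $P\subset B$, consider the map
$$\varinjlim_{U\supset P}\mathbf C(\pi^{-1}\overline U)\longrightarrow R\Gamma(P,\mathcal C).$$
It is a quasi-isomorphism when $P$ is a point. Applying Lemma 6.1 to its cone gives a ring isomorphism
$$QH^*(M;\Lambda)\cong H^*(B,\mathcal C).\tag{7.1}$$

Each $Y_b$ has a basis of affinoid neighbourhoods. By Tate acyclicity, coherent sheaves have no higher direct images under $\check\pi$. Hence
$$H^i(B,\wedge^q\mathcal T)=H^i(Y,\wedge^qT_Y).\tag{7.2}$$
In particular, $H^0(Y,\mathcal O_Y)=QH^0(M;\Lambda)=\Lambda$, so $Y$ is connected.

*Proof of Theorem B(3).* Choose $\sigma\in H^n(M;\mathbb Q)$ with $\sigma|_F\ne0$. By (7.1), it defines a section $\nu$ of $\wedge^nT_Y$.

*The section is nonzero.* Let $K$ be the preimage of a small ball centred at $b\in B_0$. Apply [G1, Theorems 2 and 3(3)] to $K\subset M$, where the larger domain has empty boundary. These results say that, for small $\delta$, the restriction $H_\delta(M)\to H_\delta(K)$ is ordinary restriction into a direct summand given by $H^*(K)$.

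Thus $T^a\sigma$ has nonzero image for $0<a<\delta$. On a regular box $K_{b,t}\supset K$, all torsion is killed by every positive power of $T$. So $\sigma$ is nonzero in $SH^n(K_{b,t})$. Since $t$ can be arbitrarily small, $\nu\ne0$.

*The volume form.* The BV operator $\Delta$ generates the Schouten bracket. So its component $\wedge^nT_Y\to\wedge^{n-1}T_Y\cong\Omega^1_Y\otimes\wedge^nT_Y$ is, up to sign, a connection. The section $\nu$ is flat, because $\Delta$ vanishes on $QH^*(M)$.

In characteristic zero, the zero set of a flat section is open and closed. Hence $\nu$ vanishes nowhere. Put $\Omega=\nu^{-1}$.

The difference between $\Delta$ and the divergence of $\Omega$ is a derivation of degree $-1$, so it is contraction with a one-form. It kills $\nu$, and therefore vanishes.

*Formality.* We follow the splitting method of Deligne and Illusie [DI]. The quasi-isomorphism $\tau_{\le0}\mathcal C\to\mathcal O$ makes $\mathcal C$ a commutative algebra in the derived $\infty$-category of $\mathcal O$-modules. The composite
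$$\mathcal C\xrightarrow{\ \sigma\ }\mathcal C[n]\longrightarrow\mathcal H^n(\mathcal C)=\mathcal O\nu\cong\mathcal O$$
is an $\mathcal O$-linear retraction of the unit. Hence $\tau_{\le1}\mathcal C\simeq\mathcal O\oplus\mathcal T[-1]$.

The resulting map $\mathcal T[-1]\to\mathcal C$ extends to the free commutative algebra on $\mathcal T[-1]$. In characteristic zero, this gives an algebra map
$$\bigoplus_q\wedge^q\mathcal T[-q]\longrightarrow\mathcal C.$$
It is an isomorphism on cohomology sheaves. Take hypercohomology and use (7.1) and (7.2). ∎

## 8. The local models and threefolds

An *affine log Calabi–Yau variety* is a complement $X=\overline X\setminus\mathbf D$. Here $\overline X$ is smooth and projective, $\mathbf D=\bigcup D_i$ is an anticanonical simple normal crossings divisor, and $\sum\kappa_iD_i$ is ample for some integers $\kappa_i>0$.

**Proposition 8.1.** *An affine log Calabi–Yau variety satisfies (T2) and (T3).*

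*Proof.* We refine the finiteness argument of [P].

Ganatra and Pomerleano [GP] compute $SH^*(X)$ using arbitrarily fine roundings of a domain with corners, the complement of tubular neighbourhoods of the $D_i$. After rescaling, the actions of the orbits tend to their weighted winding numbers, which are integers.

Take the gauge of this domain. Then $SH^{<a}$ is constant for $w<a\le w+1$, with $w\in\mathbb Z_{\ge0}$. It equals the cohomology $\mathcal R_w$ of the $w$-th step of their filtration.

The sum $\mathcal R=\bigoplus_w\mathcal R_w$ is a graded-commutative ring. Continuation is multiplication by an element $s$ of weight one. The long exact sequence of the filtration gives an injective ring map $\mathcal R/s\mathcal R\to E_1$, where $E_1$ is the first page of their spectral sequence.

We use two results from [GP, Theorem 1.1] and [P, Theorems 1.1–1.2 and their proofs].

- $E_1$ is a finite module over its cohomological degree zero part $E_1^0$, which is a finitely generated ring of Stanley–Reisner type.
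- The spectral sequence degenerates in degree zero, so $\mathcal R^0/s\mathcal R^0=E_1^0$.

It follows that $\mathcal R^0$ is generated by $s$ and finitely many homogeneous elements of positive weight. Setting $s=1$ gives (T3).

Next, $\mathcal R/s\mathcal R$ is a submodule of a finite module over the noetherian ring $E_1^0$. By the graded Nakayama lemma, $\mathcal R$ is finite over the noetherian ring $\mathcal R^0$. So its $s$-power torsion is killed by a fixed power of $s$. This is (T2). ∎

*Proof of Theorem C.* We first compactify $X_{k,l}$.

In $\mathbb P^k\times\mathbb P^l$, let $D_0,\dots,D_k$ be the preimages of the coordinate hyperplanes of $\mathbb P^k$. Let $E_0$ be the preimage of the hyperplane $H=\{1+\sum y_j=0\}\subset\mathbb P^l$. For $i=1,\dots,k$, blow up the intersection of $E_{i-1}$ with the strict transform of $D_i$, and call the exceptional divisor $E_i$. Let $\mathbf D$ be the strict transform of the toric boundary.

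Each centre has codimension two and lies generically in one boundary component. So $\mathbf D$ is anticanonical.

Transversally to $H$, the construction is toric. The divisors $E_i$ correspond to a lattice basis $e_0,\dots,e_k$, and $D_i$ corresponds to $e_i-e_{i-1}$, with indices modulo $k+1$. The final fan contains the cone spanned by $e_0,\dots,e_k$. Hence $\mathbf D$ has simple normal crossings, and its complement is $X_{k,l}$.

A strictly convex support function vanishing on that cone gives a divisor $\sum\kappa_iD_i$, with all $\kappa_i>0$, that is ample over $\mathbb P^l$. Adding a large multiple of the boundary of $\mathbb P^l$ makes it ample. Thus $X_{k,l}$ is affine log Calabi–Yau, and so is any product of such varieties. Proposition 8.1 gives (T2) and (T3).

For (T1), Abouzaid and Sylvan [AS] identify the wrapped Fukaya category $\mathcal W$ of $X_{k,l}$, graded by its logarithmic volume form, with the derived category of coherent sheaves on $X_{l,k}$. The latter variety is smooth, irreducible and affine.

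For Weinstein manifolds, the closed-open map $SH^*\to HH^*(\mathcal W)$ is a ring isomorphism, and the open-closed map is a module isomorphism [Ga1, GPS]. The open-closed map intertwines Connes' operator with $\Delta$ [Ga2].

On both sides, the Cartan formula expresses the action of a bracket through this operator and the module structure. The modules are faithful, so the brackets agree. The Hochschild–Kostant–Rosenberg theorem now gives (T1). For products, use the Künneth formula. ∎

*Proof of Corollary D.* By Theorem B,
$$H^2(M;\Lambda)\cong H^2(\mathcal O_Y)\oplus H^1(T_Y)\oplus H^0(\wedge^2T_Y).$$
Since $b_1(M)=0$, we have $H^1(\mathcal O_Y)=0$. Serre duality gives $H^2(\mathcal O_Y)=0$.

A nonzero bivector field on $Y$ would have a finite, locally concave valuation function on $B_0$. The minimum principle in the proof of Theorem A(1) would then produce an invariant class in $H^2(F)$. So $H^0(\wedge^2T_Y)=0$.

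The ring isomorphism therefore identifies the triple quantum product on $H^2(M;\Lambda)$ with the cup product $H^1(T_Y)^{\otimes3}\to H^3(\wedge^3T_Y)$. This is the Yukawa coupling.

*Schoen's threefold.* The rational elliptic surface has an almost toric fibration over a disc with twelve nodes and no corners [LS]. Let $W$ be the part over the open disc. It has $H_1(W)=0$. Its end is $E\times S^1\times(0,\delta)$, where $E$ is a symplectic two-torus fibred over a circle.

Glue $W\times E$ to $E\times W$ along their ends, reversing both the last circle and the interval. The result is the standard model $M\to S^3$ of Schoen's threefold. It has $b_1(M)=0$, and its discriminant consists of 24 circles. We check the remaining hypotheses.

- *Grading.* The oriented vertical Lagrangian distribution trivializes the canonical bundle away from a set of codimension four. The trivialization extends, and the fibres have Maslov class zero.
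- *Tameness.* A nodal fibre of $W$ is the skeleton of its Weinstein neighbourhood, the self-plumbing of $T^*S^2$. The completion is $X_{1,1}$. The gradings agree, because the double point has index one for both. So each singular fibre of $M$ has a chart in $X_{1,1}\times T^*S^1$.
- *Polyhedrality.* A node has a neighbourhood covered by two rectangles, one on each side of its invariant line, with the node in the interior of an edge. Take products with intervals.
- *Monodromy.* Let $e_0$ be the class of the gluing circle, and let $e_1,e_2$ be the fibre circles of the two copies of $E$. Since $H_1(W)=0$, the vanishing cycles of the $j$-th half span $\langle e_0,e_j\rangle$. The two-forms invariant under that half are the multiples of $e_0^*\wedge e_j^*$. So no nonzero class is invariant under both halves.
- *Fibre class.* Since $H_1(W)=0$, every degree two class on the end of $W$ extends over $W$. So the class $e_0^*e_1^*e_2^*$ on the gluing region extends over both halves. Hence $[F]\ne0$. ∎
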